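\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\Ric}{\textnormal{Ric}}
\newcommand{\tr}{\textnormal{tr}}
\newcommand{\we}{\wedge}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\fl}{\mathfrak f}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{defin}[lemma]{Definition}
\newtheorem{notation}[lemma]{Notation}
\newtheorem{cor}[lemma]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Gluing metrics of negative intermediate Ricci curvature\\ on arbitrary closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $M$ be a closed smooth manifold of dimension $n\geq 4$. We show that $M$ carries a Riemannian metric with $\Ric_{n-2}<0$, which means that any $n-2$ eigenvalues of any Jacobi operator have negative sum. This strengthens Lohkamp's theorem that $M$ carries a metric of negative Ricci curvature. In particular, every closed four-manifold admits $\Ric_2<0$. This is optimal, since $\Ric_1<0$ means negative sectional curvature. The same conclusion holds for $\Ric_{n-d}<0$, with $d$ arbitrary, provided that $n\geq d^2+6d+6$. The metrics are assembled from explicit pieces, which are glued along hypersurfaces where the second fundamental form jumps in a definite direction.
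\end{abstract}

\section{Introduction and statement of results}
Metrics of negative Ricci curvature were constructed on all closed three-manifolds by Gao and Yau \cite{gy} (see also Brooks \cite{br}), and on all closed manifolds of dimension at least three by Lohkamp \cite{lo}. Negative sectional curvature, in contrast, forces a closed manifold to be aspherical. The intermediate Ricci curvatures $\Ric_k$ interpolate between these two notions, and one may ask for which $k$ the condition $\Ric_k<0$ restricts the topology. To our knowledge this has been open for every $2\leq k\leq n-2$, even for the sphere $S^n$.

We approach the question with the gluing method of Kosovski\u{\i} \cite{k1} and Schlichting \cite{sch}. There a jump $L$ of the second fundamental form is spread over a thin layer. This creates a large curvature term of one sign, which absorbs all bounded terms away from its kernel. On the kernel the sign of $L\we L$ decides. In \cite{sch} the method is applied to several lower curvature bounds, including bounds on $\Ric_2$, called flag curvature there. We use it for upper bounds.

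Let $R$ be the curvature tensor of an $n$-dimensional Riemannian manifold, with the sign chosen so that $R(v,e,v,e)$ is the sectional curvature for orthonormal $v,e$. A \emph{$k$-flag} is a pair $\fl=(v,W)$ consisting of a unit vector $v$ and a $k$-dimensional subspace $W\subset v^\perp$. We put
\[R(\fl)=\sum_{i=1}^k R(v,e_i,v,e_i),\]
where $e_1,\dots,e_k$ is an orthonormal basis of $W$. The same notation is used for any tensor with the symmetries of $R$.

\begin{defin}
A metric has $\Ric_k<0$ if $R(\fl)<0$ for all $k$-flags $\fl$.
\end{defin}

The cases $k=1$ and $k=n-1$ are negative sectional and negative Ricci curvature. By averaging, $\Ric_k<0$ implies $\Ric_{k+1}<0$. For $k\geq n$ the condition is empty. Our main result is the following.

\begin{thm}\label{main}
Every closed smooth manifold of dimension $n\geq4$ admits a Riemannian metric with $\Ric_{n-2}<0$.
\end{thm}

By the Gauss equation, every minimal hypersurface of such a metric has negative Ricci curvature. In dimension four Theorem \ref{main} answers the question completely: $\Ric_k<0$ restricts the topology only for $k=1$. In high dimensions one can go further.

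\begin{thm}\label{second}
Let $d\geq1$ and $n\geq d^2+6d+6$. Then every closed smooth $n$-manifold admits a Riemannian metric with $\Ric_{n-d}<0$.
\end{thm}

We do not decide the remaining cases, such as $k=2$ and $n\geq5$. Lohkamp's theorem is not used in the proofs.

\medskip
\noindent
Plan of the proof of Theorem \ref{main}:
\begin{itemize}
\item Section 2 collects curvature formulas and two elementary lemmas.
\item In Section 3 we prove a gluing theorem for $\Ric_k<0$, following \cite{k1,sch}. Kosovski\u{\i} \cite{k2} and Wang and Zhu \cite{wz} have studied gluing under upper curvature bounds. Reiser and Wraith \cite{rw} treat $\Ric_k>0$, and Frerichs \cite{fr} treats general curvature cones. We regard this section as a variant of these results.
\item In Section 4 we attach handles. This reduces the problem to finding compact domains in Euclidean spaces that carry metrics with $\Ric_k<0$ and arbitrarily concave boundary.
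\item In Section 5 we show that any amount of concavity can be increased indefinitely if the boundary splits in a suitable way. This is done by gluing finitely many metrics of Kasner type.
\item In Section 6 we construct the required domains. As in \cite{gy,br}, the starting point is hyperbolic geometry in the three-sphere. We also use a hyperbolic link complement in $S^4$ found by Ivan\v{s}i\'c \cite{i1,i2}.
\end{itemize}
Theorem \ref{second} is proved in Section 7.

\section{Definitions and auxiliary identities}
Throughout, $k\geq2$. The second fundamental form of a hypersurface with unit normal $\nu$ is $A(X,Y)=\la\nabla_X\nu,Y\ra$. For a boundary we take the outward normal, so that a Euclidean ball has $A>0$.

\begin{notation}
For symmetric bilinear forms $A,B$ we let $A\we B$ be their Kulkarni--Nomizu product, normalized as in \cite{sch} by
\[(A\we B)(v,e,v,e)=\tfrac12\bigl(A(v,v)B(e,e)+A(e,e)B(v,v)\bigr)-A(v,e)B(v,e).\]
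We write $S\preceq T$ if $S(v,e,v,e)\leq T(v,e,v,e)$ for all $v,e$.
\end{notation}

If $A,B\geq0$, then $A\we B\succeq0$ by the Cauchy--Schwarz inequality. We need three standard sets of formulas.

\medskip
\noindent\emph{Collars.} Let $g=dr^2+\gamma_r$. The slices have second fundamental form $A=\frac12\gamma_r'$; let $\mathbf A$ be the corresponding endomorphism. For $X,Y$ tangent to a slice,
\begin{equation}\label{collar}
\begin{split}
R(X,Y,X,Y)&=(R^{\gamma_r}-A\we A)(X,Y,X,Y),\\
R(\partial_r,X,\partial_r,X)&=-\tfrac12\gamma_r''(X,X)+|\mathbf AX|^2 .
\end{split}
\end{equation}
By the Codazzi equation, the components with exactly one entry $\partial_r$ are given by the covariant derivative of $A$ along the slice. Thus $\gamma_r''$ enters $R$ only through the term $-\gamma_r''\we dr^2$.

\medskip
\noindent\emph{Conformal changes.} The sectional curvature of a plane $\Pi$ for the metric $e^{2U}g$ is
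\begin{equation}\label{conf}
e^{-2U}\Bigl(\sec_g(\Pi)-\tr_\Pi\nabla^2U+\bigl|dU|_\Pi\bigr|^2-|dU|^2\Bigr).
\end{equation}
The principal curvatures $\kappa_i$ of a hypersurface become $e^{-U}(\kappa_i+\nu U)$.

\medskip
\noindent\emph{Warped products} (cf.\ \cite{bo}). Let $g=g_B+\sum_i h_i^2\gamma_i$ with positive functions $h_i$ on the base $B$, and put $\hat\gamma_i=h_i^2\gamma_i$. Then
\begin{equation}\label{warp}
R=R^{g_B}+\sum_i h_i^2R^{\gamma_i}-2\sum_i\frac{\nabla^2h_i}{h_i}\we\hat\gamma_i-\sum_{i,l}\frac{\la\nabla h_i,\nabla h_l\ra}{h_ih_l}\,\hat\gamma_i\we\hat\gamma_l .
\end{equation}

\begin{lemma}\label{absorb}
Let $a,b$ be continuous functions on a compact space, with $b\geq0$ everywhere and $a<0$ on $\{b=0\}$. Then there is $c>0$ such that $a-Cb\leq-c$ for all large $C$.
\end{lemma}
\begin{proof}
The open sets $\{a-Cb<0\}$ increase with $C$ and cover the space, so one of them is the whole space.
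\end{proof}

\begin{lemma}\label{factor}
Let $E$ be a Euclidean space of dimension $n=k+d$, where $d\geq 1$, and let $\pi$ be the orthogonal projection onto a subspace $E_1$ of dimension $b>d$. Let $R_1$ be a curvature tensor on $E_1$ with $\Ric_{b-d}<0$. Then $\pi^*R_1(\fl)\leq0$ for every $k$-flag $\fl=(v,W)$ of $E$, with equality only if $\pi v=0$.
\end{lemma}
\begin{proof}
If $\pi v=0$, the value is zero. Otherwise consider the quadratic form $J(e)=R_1(\pi v,\pi e,\pi v,\pi e)$ on $E$. Its eigenvalues are zeros together with its eigenvalues $\mu_1\leq\dots\leq\mu_{b-1}$ on $E_1\cap(\pi v)^\perp$. By assumption $\mu_d+\dots+\mu_{b-1}<0$. Hence $\mu_d<0$, and $\mu_1,\dots,\mu_{d-1}$ are the $d-1$ smallest eigenvalues of $J$. The space $V=\R v\oplus W$ has codimension $d-1$, and $J(v)=0$. Therefore
\[\pi^*R_1(\fl)=\tr J-\tr_{V^\perp}J\leq\mu_d+\dots+\mu_{b-1}<0.\qedhere\]
\end{proof}

\section{The curvature tensor of the glued metric $g_\delta$}
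Let $(X_0,g_0)$ and $(X_1,g_1)$ be compact $n$-manifolds, glued by an isometry along a union $\Sigma$ of boundary components. Let $\gamma$ be the metric of $\Sigma$. Let $A_0$ and $A_1$ be the second fundamental forms of $\Sigma$ for $g_0$ and $g_1$, \emph{both} taken with respect to the normal pointing from $X_0$ to $X_1$. Put
\[L=A_1-A_0,\qquad A_s=A_0+sL .\]

\begin{thm}\label{glue}
Suppose that $g_0$ and $g_1$ have $\Ric_k<0$, that $L>0$, and that
\begin{equation}\label{tang}
(R^\gamma-A_s\we A_s)(\fl)<0\quad\text{for all $s\in[0,1]$ and all $k$-flags $\fl$ tangent to $\Sigma$.}
\end{equation}
Then $X_0\cup_\Sigma X_1$ has a smooth metric with $\Ric_k<0$ that agrees with $g_0$ and $g_1$ outside an arbitrarily small neighborhood of $\Sigma$. Condition \eqref{tang} holds automatically if $A_0\geq0$.
\end{thm}
\begin{proof}
If $A_0\geq0$, then
\[A_s\we A_s-A_0\we A_0=2sA_0\we L+s^2L\we L\succeq0 .\]
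So the left hand side of \eqref{tang} is at most $R^{g_0}(\fl)<0$, which proves the last assertion.

In Fermi coordinates we have $g_i=dr^2+\gamma^i_r$, with $r\leq0$ on $X_0$ and $r\geq0$ on $X_1$. Extend both families smoothly to all small $|r|$, and write
\[\gamma^1_r-\gamma^0_r=2rL+r^2Q_r\]
with $Q_r$ smooth. Fix a smooth function $\varphi$ with $\varphi(r)=0$ for $r\leq-1$, $\varphi(r)=r$ for $r\geq1$, and $\varphi''>0$ on $(-1,1)$. Put $\varphi_\delta(r)=\delta\varphi(r/\delta)$ and
\[g_\delta=dr^2+\gamma^\delta_r,\qquad \gamma^\delta_r=\gamma^0_r+2\varphi_\delta L+\varphi_\delta^2Q_r .\]
This is a smooth metric for small $\delta$. It equals $g_0$ for $r\leq-\delta$ and $g_1$ for $r\geq\delta$.

Let $|r|\leq\delta$ and $s=\varphi_\delta'(r)\in[0,1]$. Since $0\leq\varphi_\delta\leq\delta$, we have, up to errors $O(\delta)$ in $C^2(\Sigma)$,
\[\gamma^\delta_r\approx\gamma,\qquad \partial_r\gamma^\delta_r\approx2A_s,\qquad
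\partial_r^2\gamma^\delta_r\approx 2\varphi_\delta''\,(L+\varphi_\delta Q_r)+\partial_r^2\gamma^0_r|_{r=0}+2s^2Q_0 .\]
The collar formulas therefore give
\[R^{g_\delta}=S_s-2\varphi_\delta''\,(L+\varphi_\delta Q_r)\we dr^2+O(\delta).\]
Here $S_s$ is a field of curvature tensors along $\Sigma$ that depends continuously on $s$ and does not depend on $\delta$. The tensors $S_0$ and $S_1$ are the curvature tensors of $g_0$ and $g_1$. On $T\Sigma$ we have $S_s=R^\gamma-A_s\we A_s$.

Identify the flags of $g_\delta$ with those of $dr^2+\gamma$ by the symmetric square root of $\gamma^{-1}\gamma^\delta_r$. This map is $O(\delta)$-close to the identity and preserves $dr$. Put
\[b(\fl)=dr(v)^2+\sum_i dr(e_i)^2 ,\]
which vanishes exactly on the flags tangent to $\Sigma$. For small $\delta$ we have $L+\varphi_\delta Q_r\geq c\gamma^\delta_r$ with a fixed $c>0$. Moreover $2(\gamma^\delta_r\we dr^2)(\fl)\geq b(\fl)$. Hence
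\begin{equation}\label{layer}
R^{g_\delta}(\fl)\leq S_s(\fl)-c\,\varphi_\delta''\,b(\fl)+O(\delta).
\end{equation}

Choose $\eta>0$ such that $S_s(\fl)\leq-\eta$ for all flags whenever $s\leq\eta$ or $s\geq1-\eta$. For these $s$ the right hand side of \eqref{layer} is negative if $\delta$ is small. For $s\in[\eta,1-\eta]$ we have $\varphi_\delta''\geq c_\eta/\delta$ with $c_\eta>0$. By \eqref{tang} and Lemma \ref{absorb}, the right hand side is again negative if $\delta$ is small.
\end{proof}

\begin{defin}\label{almost}
A union $\Sigma$ of boundary components, with induced metric $\gamma$, is \emph{almost convex} if at each of its points one of the following holds:
\begin{itemize}
\item[(a)] $A\geq0$;
\item[(b)] for some $a>0$ we have $A\geq-a\gamma$, and all sectional curvatures are less than $-a^2$.
\end{itemize}
\end{defin}

The next lemma uses a rapidly expanding collar, in the manner of Farrell and Jones \cite{fj}.

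\begin{lemma}\label{funnel}
Let $X$ be compact with $\Ric_k<0$, let $\Sigma\subset\partial X$ be almost convex, and let $\hat\gamma$ be any metric on $\Sigma$. After attaching a collar along $\Sigma$ and changing the metric near $\Sigma$, we obtain a metric with $\Ric_k<0$ whose new boundary has $A>0$ and is a constant multiple of $\hat\gamma$.
\end{lemma}
\begin{proof}
Choose metrics $\gamma_r$, $r\in[0,1]$, with $\gamma_0=\gamma$, $\frac12\gamma_0'=A$, and $\gamma_r=\hat\gamma$ near $r=1$. Consider $g=dr^2+e^{2\lambda r}\gamma_r$. The slices have shape operator $\lambda\,\mathrm{id}+\frac12\gamma_r^{-1}\gamma_r'$. By the collar formulas, $R=-\lambda^2g\we g+O(\lambda)$ in orthonormal frames. So $g$ has negative sectional curvature for large $\lambda$.

At $r=0$ we have $L=\lambda\gamma$. For orthonormal $v,e\in T\Sigma$ and $\sigma=s\lambda\geq0$,
\[(R^\gamma-A_s\we A_s)(v,e,v,e)=R^X(v,e,v,e)-\sigma\bigl(A(v,v)+A(e,e)\bigr)-\sigma^2 .\]
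In case (a) this is at most $R^X(v,e,v,e)$. In case (b) it is at most $R^X(v,e,v,e)+a^2<0$. Thus \eqref{tang} holds, and Theorem \ref{glue} applies.
\end{proof}

\section{Attaching handles}

\begin{defin}\label{cap}
A compact manifold $P$ with nonempty boundary is a \emph{$k$-cap} if there is a metric $\gamma$ on $\partial P$ with the following property. For every $\Lambda>0$, the metric $\gamma$ extends to a metric on $P$ with $\Ric_k<0$ and $A\leq-\Lambda\gamma$.
\end{defin}

Suppose that $X$ has $\Ric_k<0$ and a boundary part with $A>0$ that is isometric to a multiple of $(\partial P,\gamma)$. Rescale $P$ and take $\Lambda$ large. By Theorem \ref{glue} we can then glue $P$ to $X$, preserving $\Ric_k<0$.

We attach handles as thin tubes around their cores, as Sha \cite{sha} does for $p$-convex boundaries. For handles of large index the core is a cap.

\begin{lemma}\label{handle}
Let $X$ be a compact $n$-manifold with $\Ric_k<0$, and let $\Sigma\subset\partial X$ be almost convex. Let $X'$ be obtained by attaching a $j$-handle to $\Sigma$, where $1\leq j\leq n-1$. If $j>k$, assume that the disc $D^j$ is a $k$-cap. Then $X'$ has a metric with $\Ric_k<0$ that is unchanged near $\partial X\setminus\Sigma$ and for which the rest of $\partial X'$ is almost convex.
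\end{lemma}
\begin{proof}
We may rescale the metric, provided that we undo the rescaling at the end. Let $S^{j-1}\times\R^{n-j}\subset\Sigma$ be the attaching region, with coordinate $y\in\R^{n-j}$. If $j>k$, let $\gamma_S$ be a metric on $S^{j-1}$ as in Definition \ref{cap}. Otherwise let $\gamma_S$ be arbitrary. By Lemma \ref{funnel} we may assume that $\Sigma$ has $A>0$, and that its metric $\hat\gamma$ equals $\gamma_S+|dy|^2$ for $|y|\leq2$.

\medskip\noindent
1) \emph{A collar.} Fix a closed convex set $\mathcal C$ with smooth boundary in the $(\rho,t)$-plane, obtained from the quadrant $\{\rho\geq0,\ t\geq1\}$ by rounding the corner inside $[0,1]\times[1,2]$. Let $C_0>0$ bound the curvature of $\partial\mathcal C$. Let $K_0$ be an upper bound for the sectional curvature of $dt^2+\hat\gamma$. On $\Sigma\times[0,3]$ put
\[g_1=e^{2\chi(t)}(dt^2+\hat\gamma),\qquad\chi(t)=\mu(e^t-1),\qquad\mu\geq1 .\]
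By \eqref{conf}, $\sec_{g_1}\leq(K_0-\mu)e^{-2\chi}$. The slice $t=0$ has second fundamental form $\mu\hat\gamma$. Fix $\mu$ so large that $K_0-\mu<-C_0^2$ and $\mu\hat\gamma>A$. By Theorem \ref{glue} we can glue this collar to $X$ without changing $g_1$ on $\{t\geq\frac12\}$.

\medskip\noindent
2) \emph{Bending the boundary.} For $0<\delta<1$, let $H_\delta\subset\Sigma\times[0,3]$ be the hypersurface given by $(|y|-\delta,t)\in\partial\mathcal C$ where $|y|\leq2$, and by $t=1$ elsewhere. For $t\geq2$ it is the tube $|y|=\delta$. Orient it by the normal $\nu$ that points into $\mathcal C$. Then $\nu t\geq0$.

For the product metric, the principal curvatures of $H_\delta$ are zero along $S^{j-1}$, nonnegative along the spheres $|y|=\mathrm{const}$, and at least $-C_0$ along the profile curve. For $g_1$ they are therefore at least $-C_0e^{-\chi}$. By the choice of $\mu$, condition (b) of Definition \ref{almost} holds along $H_\delta$ \emph{for every $\delta$}.

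\medskip\noindent
3) \emph{The core.} The submanifold $S^{j-1}\times\{y=0\}\times[2,3]$ is totally geodesic for $g_1$, so it is negatively curved. Its boundary $t=3$ has $A>0$ and is a multiple of $\gamma_S$. Attach $D^j$ along this boundary, and call the resulting disc $D$.

There is a metric $g_D$ on $D$ with $\Ric_k<0$ that agrees with $g_1$ on $\{2\leq t\leq\frac52\}$. For $j>k$ this follows from the cap property. For $j\leq k$ the curvature condition is empty.

\medskip\noindent
4) \emph{Thickening the core.} Let $N$ be a smooth positive function on $D$ that equals $e^{\chi}$ on $\{2\leq t\leq\frac52\}$. The metric $g_2=g_D+N^2|dy|^2$ on $D\times\R^{n-j}$ agrees with $g_1$ where $2\leq t\leq\frac52$ and $|y|\leq2$.

Let $\zeta\geq0$ be a smooth function on $D$ whose zero set is $\{2\leq t\leq\frac94\}$. Put
\[g_3=e^{2U}g_2,\qquad U=C\zeta|y|^2 .\]
Along $D\times\{0\}$ both $U$ and $dU$ vanish, so \eqref{conf} gives
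\[R^{g_3}(\fl)=R^{g_2}(\fl)-4C\zeta\,(|dy|^2\we g_2)(\fl).\]
The last term vanishes only if $\zeta=0$ or $\fl$ is tangent to $D$. In the first case $R^{g_2}(\fl)=R^{g_1}(\fl)<0$. In the second case $R^{g_2}(\fl)=R^{g_D}(\fl)<0$, because $D\times\{0\}$ is totally geodesic. By Lemma \ref{absorb} we can fix $C$ such that $g_3$ has $\Ric_k<0$ along $D\times\{0\}$. It then has $\Ric_k<0$ on $D\times\{|y|\leq\delta\}$ for some $\delta\in(0,1)$.

The tube $|y|=\delta$ has $A\geq0$ for $g_2$. Since $\nu U\geq0$, it has $A\geq0$ for $g_3$ as well.

Now take the union of $X$, the part of $\Sigma\times[0,2]$ lying below $H_\delta$, and $D\times\{|y|\leq\delta\}$. This manifold is diffeomorphic to $X'$. The metrics fit together smoothly near $t=2$, and the new boundary is almost convex.
\end{proof}

\begin{prop}\label{fill}
Let $n>k$, and suppose that $D^j$ is a $k$-cap for all $k<j<n$. Let $M$ be a compact connected $n$-manifold whose interior contains an $n$-dimensional $k$-cap $P$. If $M$ is closed, then it admits a metric with $\Ric_k<0$. If $\partial M\neq\emptyset$, then $M$ is a $k$-cap.
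\end{prop}
\begin{proof}
Let $Y$ be the closure of $M\setminus P$. Every component of $Y$ meets $\partial P$. Hence $Y$ can be built from a collar $\partial M\times[0,1]$, which is empty if $M$ is closed, by attaching handles of index at most $n-1$.

Given a metric $\gamma$ on $\partial M$ and $\Lambda>0$, equip the collar with $dr^2+e^{2\lambda r}\gamma$ for a large $\lambda\geq\Lambda$. This metric is negatively curved. It has $A=-\lambda\gamma$ at $r=0$ and $A>0$ at $r=1$. Use hyperbolic balls for the $0$-handles, and attach the other handles by Lemma \ref{handle}.

By Lemma \ref{funnel} we may then assume that the boundary part $\partial P$ of $Y$ has $A>0$ and is a multiple of the metric from Definition \ref{cap}. Finally we glue in $P$. None of these steps changes the metric near $\partial M$.
\end{proof}

\section{Increasing the concavity of the boundary}

\begin{defin}\label{seed}
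Let $n=k+d$ with $d\geq1$. A \emph{$k$-seed} is a compact Riemannian $n$-manifold with $\Ric_k<0$ and nonempty boundary with $A<0$, such that each boundary component has a parallel orthogonal splitting $E_1\oplus\dots\oplus E_m$ of its tangent bundle with the following properties:
\begin{itemize}
\item[(i)] $b_i:=\dim E_i\leq k-1$ for all $i$;
\item[(ii)] each local factor either has nonpositive sectional curvature, or has $b_i>d$ and $\Ric_{b_i-d}<0$.
\end{itemize}
\end{defin}

One-dimensional factors satisfy (ii). A $k$-seed of dimension $n>k+1$ is also a $(k+1)$-seed.

Fix a boundary component $\Sigma$ of a $k$-seed. Write its metric as $\gamma=\gamma_1+\dots+\gamma_m$ according to the splitting, and put $q=1+\frac1{2m}$.

\begin{lemma}\label{kasner}
If $\eta>0$ is small enough, then for every $l\in\{1,\dots,m\}$ and all constants $c_i>0$ the metric
\begin{equation}\label{kas}
dr^2+c_l^2r^{2\eta}\gamma_l+\sum_{i\neq l}c_i^2r^{2q}\gamma_i
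\end{equation}
on $(0,\infty)\times\Sigma$ has $\Ric_k<0$.
\end{lemma}
\begin{proof}
Write the metric as $dr^2+\alpha+\beta$, where $\alpha$ is the $l$-th summand. In \eqref{warp}, the terms $h_i^2R^{\gamma_i}$ are nonpositive on $k$-flags by (ii) and Lemma \ref{factor}. The remaining terms add up to $r^{-2}T$, where
\[T=2\eta(1-\eta)\,dr^2\we\alpha-2q(q-1)\,dr^2\we\beta-(\eta\alpha+q\beta)\we(\eta\alpha+q\beta).\]
Put $G=dr^2+\beta$, so that $G\we G=2\,dr^2\we\beta+\beta\we\beta$. Then
\[T\preceq\eta\,T_1-q(q-1)\,G\we G,\qquad T_1=2\,dr^2\we\alpha-2q\,\alpha\we\beta .\]
In an adapted orthonormal frame, $T_1$ and $G\we G$ are independent of the point, of $\eta$, and of the $c_i$. By Lemma \ref{absorb} it suffices to show that $T_1(\fl)<0$ whenever $(G\we G)(\fl)=0$.

Let $\fl=(v,W)$ be such a flag, and let $\pi$ be the projection onto $E_l^\perp$. Then $\pi v\we\pi e=0$ for all $e\in W$. If $\pi v\neq0$, then $\pi$ maps $\R v\oplus W$ onto a line. This gives $k+1\leq b_l+1$, contrary to (i). Hence $v\in E_l$.

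Since $W\perp v$, it follows that $\tr_W\alpha\leq b_l-1\leq k-2$. Together with $\tr_Wdr^2\leq1$ this gives $\tr_W\beta\geq1$. Therefore
\[T_1(\fl)=\tr_Wdr^2-q\,\tr_W\beta\leq1-q<0.\qedhere\]
\end{proof}

\begin{prop}\label{amplify}
Every $k$-seed is a $k$-cap.
\end{prop}
\begin{proof}
Let $\Sigma$ be a boundary component. Fix $\eta\leq\frac14$ as in Lemma \ref{kasner}. Then
\[\sigma:=\eta+(m-1)q<m .\]
Given $\tau>0$, we attach $m$ slabs to $\Sigma$, one after another. The $l$-th slab is $[\rho_le^{-\tau},\rho_l]\times\Sigma$ with the metric \eqref{kas}. Its end $r=\rho_l$ is attached to the manifold constructed so far, and the constants $c_i$ are chosen so that the boundary metrics agree. With respect to $\partial_r$, the principal curvatures of the slices lie in $[\eta/r,q/r]$.

Choose $\rho_1$ so large that $q/\rho_1$ is less than all eigenvalues of $-A$ on $\Sigma$, and put
\[\rho_{l+1}=\frac{2q}{\eta}\,e^{-\tau}\rho_l .\]
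Then $q/\rho_{l+1}<\eta/(\rho_le^{-\tau})$. At each interface, take $X_0$ to be the new slab. We have $A_0>0$ and $L>0$, so Theorem \ref{glue} applies.

Each factor has exponent $\eta$ in one slab and exponent $q$ in the other $m-1$ slabs. The final boundary metric is therefore $e^{-2\sigma\tau}\gamma$. Its outward principal curvatures are at most
\[-\eta e^{\tau}/\rho_m=-c\,e^{m\tau},\]
where $c>0$ does not depend on $\tau$. Multiply the metric by $e^{2\sigma\tau}$. The boundary metric becomes $\gamma$, and $A\leq-c\,e^{(m-\sigma)\tau}\gamma$. The coefficient tends to $-\infty$ as $\tau\to\infty$.

If there are several boundary components, we choose their parameters $\tau$ so that $\sigma\tau$ is the same for all of them.
\end{proof}

\begin{cor}\label{reduce}
Let $n>k$. Suppose that for every $j$ with $k<j\leq n$ there is a $j$-dimensional $k$-seed that embeds smoothly in $\R^j$. Then every closed $n$-manifold admits a metric with $\Ric_k<0$.
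\end{cor}
\begin{proof}
Such a seed embeds in the interior of every $j$-manifold. By Propositions \ref{amplify} and \ref{fill} and induction on $j$, the discs $D^j$ with $k<j<n$ are $k$-caps. Now apply the same two propositions to each component of the given manifold.
\end{proof}

\section{Constructing seeds in $\R^n$}
We use two known hyperbolic manifolds.
\begin{itemize}
\item The complement of the figure-eight knot in $S^3$ has a complete hyperbolic metric of finite volume \cite{ri}.
\item There are five disjoint tori in the standard smooth $S^4$ whose complement has a complete hyperbolic metric of finite volume. In \cite{i1} this is proved for a manifold homeomorphic to $S^4$, and in \cite{i2} that manifold is shown to be diffeomorphic to $S^4$.
\end{itemize}
Cutting off the cusps along horospherical tori, we obtain compact hyperbolic manifolds $Q^3\subset\R^3$ and $Q^4\subset\R^4$. Their boundaries are flat tori with $A=-\gamma$. A parallel orthonormal frame splits the tangent bundle of such a torus into lines. Hence $Q^3$ and $Q^4$ are $2$-seeds.

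\begin{lemma}\label{prod}
Let $n\geq6$, and let $F$ be a closed $(n-3)$-manifold with $\Ric_{n-5}<0$. Then $Q^3\times F$ is an $(n-2)$-seed for a suitable metric.
\end{lemma}
\begin{proof}
Lemma \ref{factor} with $d=2$ applies to both factors, so the product metric has $\Ric_{n-2}<0$. Let $\psi$ be a function on $Q^3$ with $\psi=0$ and $\nu\psi<0$ on the boundary. For small $\ve>0$ the metric $g_Q+(1+\ve\psi)g_F$ still has $\Ric_{n-2}<0$, and it has $A<0$. The boundary splits into two lines and $TF$, and this splitting satisfies (i) and (ii).
\end{proof}

In dimension five the product metric is only weakly negative on $3$-flags, and we need a second order perturbation.

\begin{lemma}\label{five}
Let $F\subset\R^3$ be a closed surface of genus two. Then $Q^3\times F$ is a $3$-seed for a suitable metric.
\end{lemma}
\begin{proof}
Write $Q=Q^3$. Let $g_F$ be a hyperbolic metric on $F$, and let $y_1,y_2,y_3$ be the coordinate functions of $\R^3$, restricted to $F$. We may assume that $Q$ has a boundary collar $T^2\times[0,1]$ with
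\[g_Q=dt^2+e^{-2t}(dx_1^2+dx_2^2),\]
the boundary being $t=1$. Choose nonzero functions $\beta_1,\beta_2,\beta_3\in C_c^\infty(0,1)$ with disjoint supports, and put $s=\sum_\alpha\beta_\alpha(t)y_\alpha$. Define
\[g_\ve'=dt^2+g_F+e^{-2t+2\ve s}dx_1^2+e^{-2t-2\ve s}dx_2^2\]
over the collar, and $g'_\ve=g_Q+g_F$ elsewhere.

Let $\psi_\alpha$ solve
\[\Delta\psi_\alpha=c-4\beta_\alpha^2\ \text{ on }Q,\qquad\psi_\alpha=0\ \text{ on }\partial Q .\]
For $c=0$ the Hopf lemma gives $\nu\psi_\alpha<0$ on $\partial Q$. Fix $c>0$ so small that this remains true, and put
\[g_\ve=g_\ve'+\ve^2\kappa,\qquad\kappa=\sum_\alpha\psi_\alpha\,dy_\alpha^2 .\]
The form $\sum_\alpha dy_\alpha^2$ is positive definite on $TF$, so the boundary has $A<0$. Its metric is the product of a flat torus and $g_F$, which satisfies (i) and (ii) for $k=3$. It remains to show that $\Ric_3<0$ for small $\ve>0$.

A $3$-flag has the form $(v,\{v,u\}^\perp)$ with $v,u$ orthonormal. The curvature of $g_\ve$ on this flag is
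\[\Phi_\ve(v,u)=\Ric(v,v)-R(v,u,v,u).\]
Identify the orthonormal pairs of $g_\ve$ with those of $g_0$ by the symmetric square root of $g_0^{-1}g_\ve$. This preserves the splitting $TQ\oplus TF$. Put $\theta^2=|v_Q|^2+|u_Q|^2$. For the product metric,
\begin{equation}\label{phi0}
\begin{split}
\Phi_0&=-2|v_Q|^2-|v_F|^2+|v_Q\we u_Q|^2+|v_F\we u_F|^2\\
&\leq-|v_Q|^2-|v_F|^2|u_Q|^2\leq-\tfrac12\theta^2 .
\end{split}
\end{equation}
Let $Z=\{\theta=0\}$ be the set of pairs tangent to $F$. On $Z$, both $\Phi_0$ and $d\Phi_0$ vanish.

\medskip\noindent
1) \emph{The value on $Z$.} On $Z$, the function $\Phi_\ve$ is the sum of $R(v,e,v,e)$ over an orthonormal basis of $TQ$. Over the collar, $g'_\ve$ is a warped product with base $[0,1]\times F$ and warping functions $h_\pm=e^{-t\pm\ve s}$. By \eqref{warp}, the sum for $g_\ve'$ is
\[-\sum_\pm\frac{\nabla^2h_\pm(v,v)}{h_\pm}=-2\ve^2ds(v)^2=-2\ve^2\sum_\alpha\beta_\alpha^2\,dy_\alpha(v)^2 .\]
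Outside the collar it is zero. At the product metric, the linearization of $R(v,e,v,e)$ in the direction $\kappa$ is $-\frac12(\nabla^2_{e,e}\kappa)(v,v)$. Hence, on $Z$,
\[\Phi_\ve=-\ve^2\sum_\alpha\bigl(2\beta_\alpha^2+\tfrac12\Delta\psi_\alpha\bigr)dy_\alpha(v)^2+O(\ve^3)
=-\frac c2\,\ve^2\sum_\alpha dy_\alpha(v)^2+O(\ve^3).\]
For small $\ve$ this is at most $-c'\ve^2$, with a fixed $c'>0$.

\medskip\noindent
2) \emph{The derivative normal to $Z$.} Moving $v$ or $u$ in a direction $e\in TQ$ gives the derivatives
\[2\bigl(\Ric(v,e)-R(v,u,e,u)\bigr)\qquad\text{and}\qquad-2R(v,u,v,e).\]
We claim that both are $O(\ve^2)$. It suffices to check this for $g_\ve'$, and only over the collar. By \eqref{warp}, the components $R(v,u,e,u)$, $R(v,u,v,e)$ and $\Ric(v,\partial_{x_i})$ vanish. Finally,
\[\Ric(v,\partial_t)=-\sum_\pm\frac{\nabla^2h_\pm(v,\partial_t)}{h_\pm}=-2\ve^2\,ds(v)\,\partial_ts .\]

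The difference $\Phi_\ve-\Phi_0$ is $O(\ve)$ in $C^2$, and $\theta$ is comparable to the distance from $Z$ in each fibre. Taylor's formula and \eqref{phi0} now give
\[\Phi_\ve\leq-\tfrac12\theta^2-c'\ve^2+C(\ve^2\theta+\ve\theta^2),\]
which is negative for small $\ve>0$.
\end{proof}

\noindent
\textbf{Proof of Theorem \ref{main}.}
We show by induction on $n\geq4$ that $\R^n$ contains an $n$-dimensional $(n-2)$-seed and that the theorem holds in dimension $n$. The seed is chosen as follows.
\begin{itemize}
\item For $n=4$ take $Q^4$.
\item For $n=5$ take the seed of Lemma \ref{five}. It lies in $\R^3\times F$, which embeds in $\R^5$.
\item For $n=6$ apply Lemma \ref{prod} to a closed orientable hyperbolic three-manifold $F$. By Whitney's theorem $F$ embeds in $\R^6$. Since $F$ is parallelizable, the normal bundle is a spin bundle of rank three over a three-manifold, hence trivial. So $\R^3\times F$ embeds in $\R^6$.
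\item For $n\geq7$ apply Lemma \ref{prod} to $F=S^{n-3}$, which admits $\Ric_{n-5}<0$ by the inductive hypothesis. Again $\R^3\times F$ embeds in $\R^n$.
\end{itemize}
There is also an $(n-1)$-dimensional $(n-2)$-seed in $\R^{n-1}$. For $n=4$ it is $Q^3$, and for $n\geq5$ it is the $(n-3)$-seed from the previous step. The theorem in dimension $n$ now follows from Corollary \ref{reduce} with $k=n-2$. \hfill$\square$

\section{A similar result for smaller $k$}
Closed hyperbolic manifolds exist in every dimension $b\geq2$ \cite{bor}, and each of them has a stably parallelizable finite cover \cite{su}. If a closed manifold $F^b$ is stably parallelizable and $c\geq b+1$, then
\begin{equation}\label{embed}
\R^c\times F\ \text{ embeds in }\ \R^{b+c}.
\end{equation}
Indeed, $F$ embeds in $\R^{b+c}$, and its normal bundle is stably trivial of rank greater than $b$, hence trivial.

\begin{prop}\label{high}
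If $d\geq1$ and $k\geq(d+2)(d+3)$, then $\R^{k+d}$ contains a $k$-seed of dimension $n=k+d$.
\end{prop}
\begin{proof}
We have $n-(d+2)\geq(d+4)(d+1)$. So we can write
\[n=(d+2)+b_1+\dots+b_m\]
with $m\geq d+4$, $b_1=\dots=b_{m-1}=d+1$ and $d+1\leq b_m\leq2d+1$. Let $(F_i,g_i)$ be a closed stably parallelizable hyperbolic manifold of dimension $b_i$, and put
\[B=T^{d+1}\times[-2,2],\qquad P=B\times F_1\times\dots\times F_m .\]
The base $B$ embeds in $\R^{d+2}$. Applying \eqref{embed} to $F_1,\dots,F_m$ in turn, we see that $P$ embeds in $\R^n$.

Equip $B$ with $g_B=dt^2+e^{-2t^2}g_T$, where $g_T$ is flat. Choose an embedding $(\sigma_1,\dots,\sigma_{d+2}):T^{d+1}\to\R^{d+2}$, and a smooth function $\beta(t)$ that is positive on $(-1,1)$ and zero elsewhere. Define functions on $B$ by
\[u_1=-(t-\tfrac12)^2,\qquad u_2=-t^2,\qquad u_{2+\alpha}=-t^2+\beta(t)\sigma_\alpha\quad(1\leq\alpha\leq d+2),\]
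and $u_i=-t^2$ for $i>d+4$.

Suppose that a unit vector $v\in TB$ satisfies $du_i(v)=0$ for all $i$. The first two functions show that $dt(v)=0$. The next $d+2$ functions then show that $|t|\geq1$. There each $u_i$ depends only on $t$, and
\begin{equation}\label{hess}
\nabla^2u_i(v,v)=-2t\,u_i'(t)>0\qquad\text{for all }i .
\end{equation}

Consider the metric
\[g=g_B+\sum_i\hat\gamma_i,\qquad\hat\gamma_i=\ve^2e^{2\lambda u_i}g_i .\]
By \eqref{warp},
\[R=S_\lambda-\ve^{-2}\sum_ie^{-2\lambda u_i}\,\hat\gamma_i\we\hat\gamma_i ,\]
where $S_\lambda$ is independent of $\ve$ in adapted orthonormal frames. By Lemma \ref{factor}, the sum is positive on a $k$-flag $\fl=(v,W)$ unless $v$ is tangent to $B$.

Let $v$ be tangent to $B$, and put $w_i=\tr_W\hat\gamma_i$. Since $\R v\oplus W$ has codimension $d-1$, we have $w_i\geq b_i-(d-1)>0$. By \eqref{warp},
\[S_\lambda(\fl)=R^{g_B}(\fl)+\lambda\Bigl(-\sum_iw_i\nabla^2u_i(v,v)-\lambda\sum_iw_i\,du_i(v)^2\Bigr).\]
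By \eqref{hess} and Lemma \ref{absorb}, the bracket is bounded above by a negative constant for all large $\lambda$. We can therefore fix $\lambda$ such that $S_\lambda(\fl)<0$ on all these flags. A second application of Lemma \ref{absorb} shows that $g$ has $\Ric_k<0$ for small $\ve$.

At $t=\pm2$ all warping functions depend only on $t$ and strictly decrease in the outward direction, so $A<0$. Each boundary component is a Riemannian product of a flat torus and negatively curved manifolds. All factors have dimension at most $2d+1\leq k-1$. Thus $P$ is a $k$-seed.
\end{proof}

\noindent
\textbf{Proof of Theorem \ref{second}.}
Put $k=n-d$, so that $k\geq(d+2)(d+3)$. For each $1\leq d'\leq d$, Proposition \ref{high} provides a $k$-seed of dimension $k+d'$ in $\R^{k+d'}$. The theorem follows from Corollary \ref{reduce}. \hfill$\square$

\end{document}
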